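\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{MTheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\area{{\mathfrak m}}
\newcommand\dbar{\bar\partial}
\newcommand\A{\mathcal A}
\newcommand\B{\mathcal B}
\newcommand\E{\mathcal E}
\newcommand\mon{\mathbf e}
\renewcommand\Re{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The corona theorem and Lipschitz graphs]{The Corona Theorem for Subsets of Lipschitz Graphs of Slope Less Than One}
\author{Claude}
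\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1985, Garnett and Jones proved the corona theorem for the complement of any closed subset of a line. Its extensions to other curves have required either a smoothness condition stronger than $C^1$ or a thickness condition on the subset. We prove the corona theorem for the complement of an arbitrary closed subset of a Lipschitz graph of slope less than one, and hence for the complement of an arbitrary compact subset of a $C^1$ curve. More precisely, corona data given on the two sides of the graph have a solution whose jump across the graph is bounded pointwise by the jump of the data. As an application, the algebras $R^t(K,\mu)\cap L^\infty(\mu)$ that Conway and Yang described for strings of beads have no corona.
\end{abstract}
\maketitle

\section{\textbf{Introduction}}

For an open subset $U$ of the sphere $\C_\infty$, let $H^\infty(U)$ be the algebra of bounded analytic functions on $U$. For $w,w'\in\C^n$, put $w\cdot w'=\sum_j w_jw_j'$ and let $|w|$ be the Euclidean norm. The \emph{corona theorem holds} for a closed unital subalgebra $\mathfrak A$ of $H^\infty(U)$ if, for every $n$ and every $F\in\mathfrak A^n$ with $\inf_U|F|>0$, there is $G\in\mathfrak A^n$ with $F\cdot G=1$. Equivalently, evaluations at points of $U$ are dense in the maximal ideal space of $\mathfrak A$.

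For a finite positive measure $\mu$ on a compact set $K$ and $1\le t<\infty$, let $R^t(K,\mu)$ be the closure in $L^t(\mu)$ of the rational functions with poles off $K$. The commutant of multiplication by $z$ on this space is $R^t(K,\mu)\cap L^\infty(\mu)$. A \emph{string of beads} is the closed unit disk with a sequence of open subdisks removed. These are centered on $\R$, have disjoint closures, and leave a nowhere dense subset of $\R$ of positive length. Our starting point is the following result from \cite{CY}.

\begin{theorem}[Conway and Yang 2022]\label{thm:CY}
Let $K$ be a string of beads. Suppose that $R^t(K,\mu)$ has no $L^t$ summand and that its set of analytic bounded point evaluations is $\operatorname{int}K$. Then there is a Borel set $E_0\subset K\cap\R$ such that the evaluation map $\rho$ is an isometric isomorphism of $R^t(K,\mu)\cap L^\infty(\mu)$ onto the algebra of those $f\in H^\infty(\operatorname{int}K)$ whose nontangential limits from above and below agree almost everywhere on $E_0$.
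\end{theorem}

Yang \cite{Y} later described the commutant for all compact sets. Theorem \ref{thm:CY} leads to algebras of bounded analytic functions on the two sides of a curve that are glued along a measurable set, and \cite{CY} singles out Lipschitz graphs as the wider setting for its methods. To find the maximal ideals of such algebras is to solve a corona problem. When the functions are glued along the complement of a closed subset $K$ of the curve, it is the classical corona problem for $\C\setminus K$.

Carleson proved the corona theorem for the disk \cite{C1} and for complements of homogeneous subsets of a line \cite{C2}. Homogeneity was removed in \cite{GJ}.

\begin{theorem}[Garnett and Jones 1985]\label{thm:GJ}
The corona theorem holds for $H^\infty(\C\setminus K)$ for every closed set $K\subset\R$.
\end{theorem}

The proof depends on reflection in the line. The next two results, from \cite{M} and \cite{N}, are the closest to ours.

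\begin{theorem}[Moore 1987; NewDelman 2011]\label{thm:MN}
The corona theorem holds for $H^\infty(\C\setminus K)$ in each of the following cases.

(a) $K$ is a compact subset of a $C^{1+\alpha}$ curve, where $\alpha>0$.

(b) $K$ is a closed homogeneous subset of a Lipschitz graph. That is, the part of $K$ in any disk of radius $r<\operatorname{diam}K$ centered on $K$ has length at least $cr$.
\end{theorem}

Enr\'iquez-Salamanca and Gonz\'alez relaxed (a) to a weaker smoothness condition, expressed through a quasiconformal map. In this paper we assume neither smoothness nor homogeneity.

\begin{definition}
Let $A:\R\to\R$ satisfy $|A(x)-A(x')|\le M|x-x'|$, and put $\zeta(x)=x+iA(x)$. We call $\Gamma=\zeta(\R)$ a \emph{Lipschitz graph of slope at most $M$}. Set
\[
\Omega_\pm=\{\zeta(x)\pm iy:\ x\in\R,\ y>0\},\qquad \Omega=\Omega_+\cup\Omega_-.
\]
For $f\in H^\infty(\Omega)$, the limits $f_\pm(x)=\lim_{y\downarrow0}f(\zeta(x)\pm iy)$ exist for almost all $x$, and they are nontangential limits. The \emph{jump} of $f$ is $[f]=f_+-f_-$. For a Borel set $E\subset\Gamma$, let $H^\infty(\Omega,E)$ be the algebra of $f\in H^\infty(\Omega)$ with $[f]=0$ almost everywhere on $\zeta^{-1}(E)$.
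\end{definition}

\begin{MTheorem}
Let $\Gamma$ be a Lipschitz graph of slope at most $M<1$. Let $n\ge1$ and $0<\delta\le1$. There is a constant $C=C(n,\delta,M)$ for which the following statements hold.

(1) If $F\in H^\infty(\Omega)^n$ and $\delta\le|F|\le1$, then there is $G\in H^\infty(\Omega)^n$ such that
\[
F\cdot G=1,\qquad |G|\le C,\qquad |[G]|\le C\,|[F]|\quad\text{a.e.}
\]

(2) For every Borel set $E\subset\Gamma$, the corona theorem holds for $H^\infty(\Omega,E)$.

(3) For every closed set $K\subset\Gamma$, the corona theorem holds for $H^\infty(\C\setminus K)$.

In (2) and (3), data with $\delta\le|F|\le1$ have a solution with $|G|\le C$.
\end{MTheorem}

\begin{corollary}\label{cor:local}
Let $K\subset\C$ be compact. Suppose that, near each of its points, $K$ lies on a rotated Lipschitz graph of slope less than one. Then the corona theorem holds for $H^\infty(\C_\infty\setminus K)$. In particular, it holds for every compact subset of an embedded $C^1$ curve.
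\end{corollary}

These results contain Theorems \ref{thm:GJ} and \ref{thm:MN}(a), and no earlier corona theorem is used in the proof. We do not settle the case of slope $M\ge1$, so Theorem \ref{thm:MN}(b) is not subsumed. The hypothesis $M<1$ enters through Lemma \ref{lem:kernel}.

The general scheme is classical. We build a smooth solution and correct it by solving a $\dbar$ equation by duality, as in Wolff's proof \cite[Chapter VIII]{Ga}. The smooth solution is assembled from local ones by Vitushkin's localization and a stopping time. Stopping times are used in a similar way in \cite{C1} and in Varopoulos's probabilistic argument \cite{V}. From \cite{CY} we take the use of the identity $f\,\mathcal C(g\mu)=\mathcal C(fg\mu)$ for Cauchy transforms. We apply it to all monomials in $F$ of bounded degree at once, which gives a matrix measure whose Cauchy transform has rank one. The new step is to combine this with the convexity of the trace norm. It replaces the Carleson measure estimates of the classical proofs.

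Section 2 collects facts about kernels, matrices and duality. Section 3 gives examples and the application to $R^t(K,\mu)$. The basic integral estimate is proved in Section 4, and the local solutions are constructed in Section 5. Section 6 proves the Main Theorem and Corollary \ref{cor:local}.

\section{\textbf{Preliminaries}}

Fix $\Gamma$, $n$ and $\delta$ as in the Main Theorem. The letters $C$ and $c$ denote positive constants that depend only on $n$, $\delta$ and $M$. Area measure is denoted by $\area$. Every $z\in\C$ can be written uniquely as $z=\zeta(x)+iy$, and the coordinates $(x,y)$ are bi-Lipschitz. Let
\[
P_t(x)=\frac{t}{\pi(x^2+t^2)}
\]
be the Poisson kernel. For $x_0\in\R$ and $t>0$, put $z^\pm=\zeta(x_0)\pm it$ and
\[
\kappa(x)=\kappa_{x_0,t}(x)=\frac1{2\pi i}\left(\frac1{\zeta(x)-z^+}-\frac1{\zeta(x)-z^-}\right)
=\frac{t}{\pi\big((\zeta(x)-\zeta(x_0))^2+t^2\big)}.
\]

\begin{lemma}\label{lem:kernel}
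We have $\Re\kappa(x)\ge cP_t(x-x_0)$ and $|\kappa(x)|+t|\kappa'(x)|\le CP_t(x-x_0)$.
\end{lemma}

\begin{proof}
Let $u=x-x_0$ and $\xi=\zeta(x)-\zeta(x_0)$. Then
\[
(1-M^2)(u^2+t^2)\le\Re(\xi^2+t^2)\le|\xi^2+t^2|\le2(u^2+t^2).
\]
All the estimates follow.
\end{proof}

The next lemma follows from the theorems of Stokes and Cauchy, applied to vertical translates of $\Gamma$, and dominated convergence.

\begin{lemma}\label{lem:cauchy}
Let $V\in H^\infty(\Omega)$.

(1) If $\phi$ is Lipschitz with compact support, then
\[
\int(\phi\circ\zeta)\,[V]\,\zeta'\,dx=2i\int V\,\dbar\phi\,d\area .
\]

(2) $V(z^\pm)=\int\kappa\,V_\pm\,\zeta'\,dx$. In particular, $\int\kappa\,\zeta'\,dx=1$ and $\sup_\Omega|V|\le C\max_\pm\|V_\pm\|_\infty$.

(3) If $V(z)=O(|z|^{-2})$ at infinity, then
\[
V(z)=\frac1{2\pi i}\int\frac{[V](x)\,\zeta'(x)}{\zeta(x)-z}\,dx,\qquad z\in\Omega.
\]
\end{lemma}

\begin{lemma}\label{lem:tele}
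Let $\ell>0$, $x_1\in\R$, $P(x)=P_\ell(x-x_1)$ and $s_j=2^{-j}\ell$. Suppose that $|k|\le P$ and that
\[
|k(x)-k(x')|\le(|x-x'|/\ell)^{1/2}P(x)\quad\text{whenever }|x-x'|\le\ell .
\]
Then, for $v\in L^1(\R)$ and $J\ge1$,
\[
\left|\int kv\,dx-\int k\,(P_{s_J}*v)\,dx\right|\le C\sum_{j>J}2^{-j/2}\int P\,|P_{s_j}*v|\,dx .
\]
\end{lemma}

\begin{proof}
We may take $\ell=1$ and $x_1=0$. Let $s\le1$. We have $P_s(u)\le2sP_1(u)$ for $|u|>1$, and $P_1*P_1\le2P_1$. Hence $|k(x)-P_s*k(x)|$ is at most
\[
P(x)\int_{|u|\le1}|u|^{1/2}P_s(u)\,du+\int_{|u|>1}\big(P(x)+P(x-u)\big)P_s(u)\,du\le Cs^{1/2}P(x).
\]
Put $v_j=P_{s_j}*v$. Then $v_{j-1}=P_{s_j}*v_j$, so
\[
\int k(v_j-v_{j-1})\,dx=\int(k-P_{s_j}*k)\,v_j\,dx .
\]
Sum over $j>J$ and use $v_j\to v$ in $L^1$.
\end{proof}

For a square matrix $X$, let $|X|=(X^*X)^{1/2}$ and let $\|X\|_1=\tr|X|$ be the trace norm. The transpose is $X^T$, and $X$ is \emph{symmetric} if $X^T=X$. Parts (2) and (3) below rest on two standard facts, Takagi's factorization and the pinching inequality.

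\begin{lemma}\label{lem:matrix}
(1) Let $U$ be unitary and put $e=\|X\|_1-\Re\tr(U^*X)$. Then $e\ge0$ and, for every vector $q$,
\[
\big|\langle U^*Xq,q\rangle-\langle|X|q,q\rangle\big|\le|q|\,\big(2e\,\langle|X|q,q\rangle\big)^{1/2}.
\]

(2) If $X$ is symmetric, then $|q^TXq|\le\langle|X|q,q\rangle$.

(3) If $X=\sum_uX_u$ is a finite sum of symmetric matrices and $\Pi$ is an orthogonal projection, then
\[
\sum_u\|\Pi^TX_u\Pi\|_1\le\sum_u\|X_u\|_1-\|X\|_1+2\|X\Pi\|_1 .
\]
\end{lemma}

\begin{proof}
(1) Write $U^*X=W|X|$ with $W$ unitary. The squared Hilbert--Schmidt norm of $|X|^{1/2}(W-I)^*$ is $\tr\big(|X|(2I-W-W^*)\big)=2e$. The difference to be estimated equals $\langle|X|^{1/2}q,|X|^{1/2}(W-I)^*q\rangle$. Apply the Cauchy--Schwarz inequality.

(2) Write $X=W^T\Sigma W$ with $W$ unitary and $\Sigma=\operatorname{diag}(\sigma_j)\ge0$. Then $|X|=W^*\Sigma W$ and $q^TXq=\sum_j\sigma_j(Wq)_j^2$.

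(3) Put $\Pi_0=I-\Pi$. The matrices $\Pi^TX_u\Pi$ and $\Pi_0^TX_u\Pi_0$ have orthogonal ranges and orthogonal initial spaces, so the trace norm of their sum is the sum of their trace norms. This sum is the average of $X_u$ and $(\Pi-\Pi_0)^TX_u(\Pi-\Pi_0)$, and $\Pi-\Pi_0$ is unitary. Therefore
\[
\|\Pi^TX_u\Pi\|_1\le\|X_u\|_1-\|\Pi_0^TX_u\Pi_0\|_1 .
\]
Sum over $u$ and use
\[
\sum_u\|\Pi_0^TX_u\Pi_0\|_1\ge\|\Pi_0^TX\Pi_0\|_1\ge\|X\|_1-2\|X\Pi\|_1 .
\]
The last inequality holds because $X-\Pi_0^TX\Pi_0=(X\Pi)^T+\Pi_0^TX\Pi$.
\end{proof}

\begin{definition}
A \emph{test function} is a function $h$ on $\Omega$ whose restriction to each $\Omega_\pm$ is rational, has no pole in $\overline{\Omega_\pm}$, and is $O(|z|^{-2})$ at infinity. The two restrictions need not be related. Given $F\in H^\infty(\Omega)^n$ with $|F|\le1$, put
\[
\|h\|_F=\int\Big(|[h]|+\big(|h_+|+|h_-|\big)\,|[F]|\Big)\,dx .
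\]
\end{definition}

\begin{lemma}\label{lem:dual}
Let $\omega$ be a bounded measurable function with compact support. Suppose that $|\int h\omega\,d\area|\le\Lambda\|h\|_F$ for all test functions $h$. Then there is a function $b$ on $\Omega$, the sum of a bounded continuous function on $\C$ and an element of $H^\infty(\Omega)$, such that
\[
\dbar b=\omega\ \text{ in }\Omega,\qquad |b_\pm|\le6\Lambda,\qquad|[b]|\le4\Lambda\,|[F]|\quad\text{a.e.}
\]
\end{lemma}

\begin{proof}
Let $b^0=\omega*\frac1{\pi z}$. This function is bounded and continuous, and $\dbar b^0=\omega$. By Fubini's theorem and Lemma \ref{lem:cauchy}(3),
\[
2i\int h\omega\,d\area=\int[h]\,(b^0\circ\zeta)\,\zeta'\,dx .
\]
Put $\sigma=|[F]|\le2$. The map $h\mapsto([h],\sigma h_+,\sigma h_-)$ sends test functions linearly into $L^1(\R)^3$, and the image of $h$ has norm $\|h\|_F$. By the Hahn--Banach theorem, there are functions $\beta_0,\beta_1,\beta_2$, bounded by $2\Lambda$, such that
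\[
2i\int h\omega\,d\area=\int\big(\beta_0[h]+\beta_1\sigma h_+-\beta_2\sigma h_-\big)\zeta'\,dx .
\]
Let $\beta_+=\beta_0+\beta_1\sigma$, $\beta_-=\beta_0+\beta_2\sigma$ and $u_\pm=\beta_\pm-b^0\circ\zeta$. Comparing the two formulas gives $\int u_\pm h_\pm\zeta'\,dx=0$ for all $h$.

For $z\in\Omega_+$ and $z^*\in\Omega_-$, define
\[
f(z)=\frac1{2\pi i}\int u_+(x)\left(\frac1{\zeta(x)-z}-\frac1{\zeta(x)-z^*}\right)\zeta'(x)\,dx .
\]
By the orthogonality just proved, this does not depend on $z^*$. So $f$ is analytic on $\Omega_+$ and $f(z^+)=\int\kappa\,u_+\zeta'\,dx$. Since $|\kappa|\le CP_t(\cdot-x_0)$ and $\int\kappa\,\zeta'\,dx=1$, the function $f$ is bounded and $f_+=u_+$ at the Lebesgue points of $u_+$. Define $f$ on $\Omega_-$ in the same way from $u_-$. Then $b=b^0+f$ has $b_\pm=\beta_\pm$, which gives the stated bounds.
\end{proof}

\section{\textbf{Examples}}

\begin{example}
Let $0<M<1$ and $A(x)=M\dist(x,\{0,1,\frac12,\frac14,\dots\})$. Let $E\subset[0,1]$ be any compact set that contains the points $2^{-k}$ and $3\cdot2^{-k-2}$ for all $k\ge0$ and has Lebesgue density zero at $0$. The set $K=\zeta(E)$ has arbitrarily short chords from the origin of slopes $0$ and $M/3$, so it lies on no $C^1$ curve. It is not homogeneous either. Thus Theorems \ref{thm:GJ} and \ref{thm:MN} do not apply to $K$, while the Main Theorem does.
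\end{example}

\begin{example}
If $n=1$, then $G=1/F$ and $|[G]|\ge|[F]|$. So the order of the jump estimate in Main Theorem (1) cannot be improved.
\end{example}

\begin{example}
Let $A(x)=M|x|$ with $M\ge1$. The function $\kappa_{0,1}$ is positive at $0$, and its argument tends to $\mp2\arctan M$ as $x\to\pm\infty$. Hence Lemma \ref{lem:kernel} fails, even after $\kappa$ is multiplied by a constant. This marks the limit of our method. It is not a counterexample to the corona theorem.
\end{example}

The Main Theorem has the following consequence for mean rational approximation.

\begin{proposition}
Under the hypotheses of Theorem \ref{thm:CY}, functions $f_1,\dots,f_n$ generate $R^t(K,\mu)\cap L^\infty(\mu)$ as an ideal if and only if $\sum_j|\rho(f_j)|$ is bounded away from zero on $\operatorname{int}K$. Thus the analytic bounded point evaluations are dense in the maximal ideal space of this algebra.
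\end{proposition}

\begin{proof}
The upper half of $\operatorname{int}K$ is bounded by a rectifiable Jordan curve. Let $\Phi$ map the upper half-plane conformally onto it, and extend $\Phi$ to the lower half-plane by $\Phi(\bar z)=\overline{\Phi(z)}$. The boundary correspondence preserves null sets and, almost everywhere, nontangential limits. Let $E$ be the set of $x\in\R$ with $\Phi_+(x)\in E_0$. Then $\Phi_-=\Phi_+$ on $E$. By Theorem \ref{thm:CY}, the map $f\mapsto\rho(f)\circ\Phi$ is an isomorphism onto $H^\infty(\C\setminus\R,E)$. Apply Main Theorem (2) with $\Gamma=\R$.
\end{proof}

\section{\textbf{An integral estimate}}

In this section and the next, $F\in H^\infty(\Omega)^n$ takes its values in
\[
Z=\{w\in\C^n:\ \delta\le|w|\le1\}.
\]
We also assume that $F$ is \emph{regular}, meaning that its restriction to each $\Omega_\pm$ extends continuously to the closure of $\Omega_\pm$ in $\C_\infty$. This assumption is removed in Section 6.

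Let $\mathcal P_d$ be the space of polynomials on $\C^n$ of degree at most $d$. We identify a polynomial $p$ with its column of coefficients, whose Euclidean norm we write as $\|p\|$. Let $\mon(w)$ be the column of monomials of degree at most $6$, so that $p(w)=\mon(w)^Tp$ for $p\in\mathcal P_6$. For a test function $h$, define the symmetric matrix functions
\[
H=h\,\mon(F)\,\mon(F)^T\quad\text{on }\Omega,\qquad N=[H]\,\zeta'\quad\text{on }\R .
\]
Since $[h\,p(F)]=[h]\,p(F_+)+h_-\big(p(F_+)-p(F_-)\big)$, we have
\begin{equation}\label{eq:N}
\int\|N\|_1\,dx\le C\|h\|_F .
\end{equation}

For a pair $\A=(a^+,a^-)$ of points of $Z$, put
\[
q^{\A}_{jk}(w)=(w_j-a^+_j)(w_k-a^-_k),\qquad
Q_\A(w)=\sum_{j,k}|q^\A_{jk}(w)|^2=|w-a^+|^2\,|w-a^-|^2 .
\]
Let $\A(x_0,t)=(F(z^+),F(z^-))$, where $z^\pm=\zeta(x_0)\pm it$.

A \emph{grid interval} is an interval $I=[x_I-\ell_I,\,x_I+\ell_I]$ with $\ell_I\in2^{\mathbb Z}$ and $x_I\in\ell_I\mathbb Z$. Put
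\[
\Delta_I=\{\zeta(x)+iy:\ x\in I,\ |y|\le2\ell_I\},\qquad W_I=I\times[\ell_I,2\ell_I],
\]
\[
\E_I=\sup_{(x_0,t)\in W_I}\ \frac1{\ell_I}\int_{\Delta_I}|h|\,Q_{\A(x_0,t)}(F)\,d\area .
\]
Thus $\E_I$ measures how far $F$ is from taking only two values on $\Delta_I$.

\begin{proposition}\label{prop:main}
For every test function $h$, we have $\sum_I\E_I\le C\|h\|_F$, where the sum runs over all grid intervals.
\end{proposition}

\begin{proof}
Fix $I$ and write $\ell=\ell_I$ and $s_j=2^{-j}\ell$. Fix also $(x_0,t)\in W_I$ and $x_1\in[x_I,x_I+\ell]$, and put $P(x)=P_\ell(x-x_1)$. The kernels $P_t(x-x_0)$ and $P_{\ell-s_j}(x-x_1)$, $j\ge1$, are comparable to $P(x)$ with absolute constants.

\emph{Step 1: the defect.} Let $X_s=P_s*N$ and $X_0=N$. Choose a unitary matrix $U$ with $X_\ell(x_1)=U|X_\ell(x_1)|$, and put
\[
e_s(x)=\|X_s(x)\|_1-\Re\tr\big(U^*X_s(x)\big)\ge0 .
\]
Since $P_{\ell-s}*X_s=X_\ell$, for $j\ge1$ we have
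\begin{equation}\label{eq:D}
D_j:=\int P_{\ell-s_j}(x-x_1)\,e_{s_j}(x)\,dx=\big(P_{\ell-s_j}*\|X_{s_j}\|_1\big)(x_1)-\|X_\ell(x_1)\|_1 .
\end{equation}
Let $D=D(x_1,\ell)=\sum_{j\ge1}2^{-j/2}D_j$.

Let $q$ be one of the polynomials $q^\A_{ik}$, where $\A=\A(x_0,t)$. Define
\[
f_s=\langle U^*X_sq,q\rangle,\qquad\mu_s=\langle|X_s|q,q\rangle,\qquad m=f_\ell(x_1)=\mu_\ell(x_1)\ge0 .
\]
By Lemma \ref{lem:matrix}(1),
\begin{equation}\label{eq:sector}
|f_s-\mu_s|\le\tau\mu_s+C\tau^{-1}e_s\qquad\text{for every }\tau>0 .
\end{equation}
With $\tau=\frac12$, this gives $\mu_s\le2\Re f_s+Ce_s$ and $|f_s|\le2\mu_s+Ce_s$. Integrate these inequalities against $P_{\ell-s_j}(x-x_1)$. As $P_{\ell-s_j}*f_{s_j}(x_1)=m$, we obtain
\begin{equation}\label{eq:two}
\int P\,\big(\mu_{s_j}+|f_{s_j}|\big)\,dx\le C(m+D_j),\qquad m\le C\int P\mu_{s_j}\,dx+CD_j .
\end{equation}

\emph{Step 2: $m\le CD$.} The polynomial $q$ vanishes at $F(z^+)$ and $F(z^-)$, so $H(z^\pm)q=0$. Let $\kappa=\kappa_{x_0,t}$. By Lemma \ref{lem:cauchy}(2),
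\[
\int\kappa f_0\,dx=\big\langle U^*\big(H(z^+)-H(z^-)\big)q,q\big\rangle=0 .
\]
By Lemma \ref{lem:kernel}, a constant multiple of $\kappa$ satisfies the hypotheses of Lemma \ref{lem:tele}. That lemma and \eqref{eq:two} give, for each $J\ge1$,
\[
\left|\int\kappa f_{s_J}\,dx\right|\le C\sum_{j>J}2^{-j/2}(m+D_j)\le C2^{-J/2}m+CD .
\]
On the other hand, Lemma \ref{lem:kernel} and \eqref{eq:sector}, with $\tau$ a small constant, give
\[
\Re(\kappa f_s)\ge(\Re\kappa-\tau|\kappa|)\,\mu_s-C\tau^{-1}|\kappa|\,e_s\ge cP\mu_s-CPe_s .
\]
By \eqref{eq:two}, therefore,
\[
\Re\int\kappa f_{s_J}\,dx\ge cm-CD_J .
\]
The constants do not depend on $J$. Fix $J$ so large that $C2^{-J/2}\le c/2$. Since $D_J\le2^{J/2}D$, we get $m\le CD$. Now Lemma \ref{lem:matrix}(2) and \eqref{eq:two} yield
\begin{equation}\label{eq:charges}
\int P\,|q^TX_{s_j}q|\,dx\le C(D+D_j),\qquad j\ge1 .
\end{equation}

\emph{Step 3: the estimate on $\Delta_I$.} The function $V=h\,q(F)^2$ satisfies $[V]\zeta'=q^TNq$ and $V(z^+)=0$. Let $\psi$ be measurable, supported in $\Delta_I$, with $|\psi|\le1$. Applying Lemma \ref{lem:cauchy}(3) to $V(z)-V(z^+)$, we find
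\[
\frac1{\ell^2}\int V\psi\,d\area=\int k\;q^TNq\,dx,
\]
where
\[
k(x)=\frac1{2\pi i\,\ell^2}\int\psi(z)\left(\frac1{\zeta(x)-z}-\frac1{\zeta(x)-z^+}\right)d\area(z).
\]
For $|x-x_I|\ge3\ell$, we have $|k(x)|+\ell|k'(x)|\le C\ell\,|x-x_I|^{-2}$. For $|x-x_I|\le5\ell$, we have $|k(x)|\le C/\ell$. Moreover $|\zeta(x)-z^+|\ge c\ell$ for all $x$, and
\[
\int_{\Delta_I}\left|\frac1{\xi-z}-\frac1{\xi'-z}\right|d\area(z)\le C|\xi-\xi'|\log\left(2+\frac\ell{|\xi-\xi'|}\right).
\]
Hence a constant multiple of $k$ satisfies the hypotheses of Lemma \ref{lem:tele}. That lemma with $J=1$ and \eqref{eq:charges} give
\[
\left|\frac1{\ell^2}\int V\psi\,d\area\right|\le C\sum_{j\ge1}2^{-j/2}(D+D_j)\le CD .
\]
Take the supremum over $\psi$ and sum over the $n^2$ choices of $q$. Since $D$ does not depend on $(x_0,t)$, we get $\E_I\le C\ell\,D(x_1,\ell)$. Averaging over $x_1$,
\[
\E_I\le C\int_{x_I}^{x_I+\ell}D(x_1,\ell)\,dx_1 .
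\]

\emph{Step 4: summation.} The function $S(s)=\int\|X_s\|_1\,dx$ is nonincreasing and lies between $0$ and $\int\|N\|_1\,dx$. By \eqref{eq:D}, $\int_\R D_j\,dx_1=S(2^{-j}\ell)-S(\ell)$. For fixed $j$ these terms telescope as $\ell$ runs through $2^{\mathbb Z}$, so
\[
\sum_I\E_I\le C\sum_{j\ge1}2^{-j/2}\sum_{\ell\in2^{\mathbb Z}}\big(S(2^{-j}\ell)-S(\ell)\big)\le C\sum_{j\ge1}j\,2^{-j/2}\int\|N\|_1\,dx .
\]
Now use \eqref{eq:N}.
\end{proof}

\section{\textbf{Construction of the building blocks}}

The objects constructed in this section depend on $F$ but not on $h$. Put $\epsilon=\delta/100$ and $\eta=\epsilon/10$. Let $B(a,r)$ denote an open ball in $\C^n$. For a pair $\A$, which we also regard as a set, let $B(\A,r)=B(a^+,r)\cup B(a^-,r)$. Fix a smooth even function $\chi$ that is nonincreasing on $[0,\infty)$, equals $1$ on $[-1,1]$, and vanishes off $[-2,2]$.

\subsection*{Blocks}
A \emph{block} is a smooth map $g$ from $Z'=\{\delta/2<|w|<2\}$ to $\C^n$ with $w\cdot g(w)=1$. One example is $g_*(w)=\bar w/|w|^2$. Given $a\in Z$ and $r\le\delta/2$, to \emph{patch $g$ on $B(a,r)$} is to replace it by
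\[
\chi\Big(\frac{2|w-a|}r\Big)\frac{\bar a}{\bar a\cdot w}+\Big(1-\chi\Big(\frac{2|w-a|}r\Big)\Big)g(w).
\]
This is again a block, since $|\bar a\cdot w|\ge\delta^2/2$ on $B(a,\delta/2)$. It is holomorphic on $B(a,r/2)$ and equals $g$ off $B(a,r)$.

For a pair $\A$, define a block $g_\A$ as follows. If $|a^+-a^-|\le20\epsilon$, patch $g_*$ on $B(a^+,50\epsilon)$. Otherwise, patch it on both of the disjoint balls $B(a^\pm,10\epsilon)$. In either case $g_\A$ is holomorphic on $B(\A,5\epsilon)$.

Every block used below comes from $g_*$ by at most three patches, of radius at least $\epsilon$. So all of them satisfy $|g|+|\nabla g|\le C$ on $Z'$, and they are Lipschitz on $Z$ with constant $C$.

\subsection*{The tree}
For a grid interval $I$, let $\varphi_I(x)=\max(0,1-|x-x_I|/\ell_I)$. The three \emph{subintervals} of $I$ are the grid intervals $J\subset I$ with $\ell_J=\ell_I/2$. We have $\varphi_I=\sum_Jc_{IJ}\varphi_J$, where $c_{IJ}=1$ for the central subinterval and $c_{IJ}=\frac12$ for the other two. For each $J$, we have $\sum_Ic_{IJ}=1$.

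By regularity, we can choose $R\in2^{\mathbb Z}$ so large that $|F-F_\pm(\infty)|<\epsilon$ at all points of $\Omega_\pm$ outside the box $\{\zeta(x)+iy:|x|,|y|\le R\}$. We can also choose $\ell_*\in2^{\mathbb Z}$, with $\ell_*<R$, so small that
\begin{equation}\label{eq:leaf}
F(\Delta_I\cap\Omega)\subset B(\A(x_I,\ell_I),\eta)\qquad\text{whenever }\ell_I=\ell_* .
\end{equation}

We build a finite tree with three roots. Each vertex $v$ carries a grid interval $I_v$, a weight $\theta_v>0$, and a sample point in $W_{I_v}$. The roots carry the intervals with $\ell_I=R$ and $x_I\in\{-R,0,R\}$, the weight $1$, and the sample point $(x_I,R)$.

Suppose that $v$ carries $I$, that its sample point is $(x_I,\ell_I)$, and that $\ell_I>\ell_*$. For each subinterval $J$ of $I$, attach to $v$ a string of $L$ successive vertices. All of them carry $J$ and the weight $c_{IJ}\theta_v$. Their sample points move in $L$ equal steps along the segment from $(x_I,\ell_I)$ to $(x_J,\ell_J)$, the last one being $(x_J,\ell_J)$. This defines the tree. We have
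\begin{equation}\label{eq:weights}
\sum_{v:\,I_v=I}\theta_v\le L\qquad\text{for every }I .
\end{equation}

Let $\A_v=(a_v^+,a_v^-)$ be the value of $\A(\cdot,\cdot)$ at the sample point of $v$, and let $v^-$ be the parent of $v$. Cauchy's estimate gives $|F'(\zeta(x)+iy)|\le C/|y|$. So we can fix $L$, depending only on $n$, $\delta$ and $M$, such that
\begin{equation}\label{eq:step}
|a_v^\pm-a^\pm_{v^-}|\le\eta .
\end{equation}

Write $\ell_v=\ell_{I_v}$ and $\E_v=\theta_v\E_{I_v}$. Proposition \ref{prop:main} and \eqref{eq:weights} give
\begin{equation}\label{eq:sumE}
\sum_v\E_v\le C\|h\|_F .
\end{equation}
Finally, put
\[
\phi_v(\zeta(x)+iy)=\theta_v\,\varphi_{I_v}(x)\,\chi(y/\ell_v).
\]
This function is Lipschitz and supported in $\Delta_{I_v}$, with $|\nabla\phi_v|\le C\theta_v/\ell_v$. If $v$ is not a leaf, then $\phi_v$ is at least the sum of the $\phi_u$ over the children $u$ of $v$, with equality where $|y|\le\ell_v/2$.

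\subsection*{The stopping rule}
We assign a block $g_u$ to each vertex $u$, working down from the roots. Some vertices are declared \emph{major} and some \emph{minor}. Both kinds are called \emph{marked}. Each root $u$ is major, with $g_u=g_{\A_u}$.

Let $u$ be any other vertex. Let $v$ be its last major proper ancestor and $v'$ its last marked proper ancestor.
\begin{enumerate}
\item[(i)] If both points of $\A_u$ are at distance at least $\epsilon$ from $\A_v$, then $u$ is major and $g_u=g_{\A_u}$.
\item[(ii)] Suppose that (i) fails and that some $a\in\A_u$ satisfies
\[
\dist(a,\A_v)\ge2\epsilon,\qquad\dist(a,\A_{v'})\ge\eta .
\]
Then $u$ is minor. The point $a$ is unique, because the other point of $\A_u$ lies in $B(\A_v,\epsilon)$. If $\dist(a,\A_v)<4\epsilon$, let $g_u=g_v$. Otherwise, let $g_u$ be $g_v$ patched on $B(a,\epsilon)$.
\item[(iii)] In all other cases, $u$ is unmarked and $g_u=g_{u^-}$.
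\end{enumerate}
The \emph{reference vertex} of $u$ is $v$ in case (i) and $v'$ in case (ii).

For column vectors $\xi$ and $\xi'$, let $\xi\wedge\xi'$ be the antisymmetric matrix $\xi\xi'^T-\xi'\xi^T$.

\begin{lemma}\label{lem:blocks}
(1) Each $g_u$ is holomorphic on $B(\A_u,4\eta)$.

(2) Let $u$ be marked and not a root, and let $\B$ be the pair at its reference vertex. Let $\Psi$ be an entry of $g_u\wedge g_{u^-}$. Then $\Psi$ is holomorphic on $B(\A_u,\eta)$. For each $a\in\A_u$, either $\dist(a,\B)\ge\eta$ or $\Psi=0$ on $B(a,\eta)$.
\end{lemma}

\begin{proof}
Let $v$ be the last major vertex at or before $u$. By construction, $g_u=g_v$ on $B(\A_v,3\epsilon)$, and $g_v$ is holomorphic on $B(\A_v,5\epsilon)$. It follows from (i) and (ii) that $g_u$ is holomorphic on $B(\A_u,5\eta)$ whenever $u$ is marked. If $u$ is unmarked, then $g_u=g_{v'}$, and each point of $\A_u$ lies in $B(\A_v,2\epsilon)$ or in $B(\A_{v'},\eta)$. This proves (1).

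The first assertion of (2) follows from (1) and \eqref{eq:step}. If $u$ is major, both points of $\A_u$ are at distance at least $\epsilon$ from $\B$. If $u$ is minor, the point chosen in (ii) is at distance at least $\eta$ from $\B$. The other point lies in $B(\A_v,\epsilon)$, and $g_u=g_v=g_{u^-}$ on $B(\A_v,3\epsilon)$.
\end{proof}

\begin{lemma}\label{lem:interp}
Let $u$, $\B$ and $\Psi$ be as in Lemma \ref{lem:blocks}(2). There are $p_{jk}\in\mathcal P_3$ with $\|p_{jk}\|\le C$ such that
\[
\Big|\Psi-\sum_{j,k}(q^\B_{jk})^4\,p_{jk}\Big|\le C\,Q_{\A_u}\quad\text{on }Z .
\]
\end{lemma}

\begin{proof}
Write $\A_u=(a^+,a^-)$ and $\eta'=\eta/(8\sqrt n)$. If $\dist(a,\B)\ge\eta$, we can choose $q_a$ among the $q^\B_{jk}$ so that both of its linear factors have modulus at least $8\eta'$ at $a$. Then $|q_a|\ge c$ on $B(a,4\eta')$.

\emph{Case I: $|a^+-a^-|\le\eta'$.} Off $B(a^+,2\eta')$ we have $Q_{\A_u}\ge c$, so only that ball matters. If $\Psi=0$ on $B(a^+,\eta)$, take all $p_{jk}=0$. Otherwise $\dist(a^+,\B)\ge\eta$, and $\Phi=\Psi/q_{a^+}^4$ is holomorphic and bounded by $C$ on $B(a^+,4\eta')$. Taylor's formula with integral remainder gives
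\[
\Phi=T+\sum_{|\alpha|=2}(w-a^+)^\alpha\,\Phi_\alpha ,
\]
where $T\in\mathcal P_1$, and the $\Phi_\alpha$ are holomorphic and bounded by $C$ on $B(a^+,3\eta')$. Replace each $\Phi_\alpha$ by its first order Taylor polynomial at $a^-$. The result is a polynomial $p\in\mathcal P_3$ with $\|p\|\le C$ and $|\Phi-p|\le CQ_{\A_u}$ on $B(a^+,2\eta')$. Then $q_{a^+}^4p$ is the required approximation.

\emph{Case II: $|a^+-a^-|>\eta'$.} Let $a$ be one of the two points and $a'$ the other. If $\dist(a,\B)<\eta$, then $\Psi=0$ near $a$, and we put $\Psi_a=0$. Otherwise, choose $i$ with $|a_i-a_i'|\ge\eta'/\sqrt n$, and let $s(w)=(w_i-a_i')^2$. Put $\Psi_a=q_a^4\,s\,T$, where $T$ is the first order Taylor polynomial of $\Psi/(q_a^4s)$ at $a$.

The function $\Psi-\Psi_{a^+}-\Psi_{a^-}$ is bounded by $C$ on $Z'$, is holomorphic on $B(\A_u,\eta)$, and vanishes together with its gradient at $a^+$ and $a^-$. So its modulus is at most $C\min_\pm|w-a^\pm|^2\le CQ_{\A_u}(w)$.
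\end{proof}

We can now estimate the total cost of changing blocks.

\begin{lemma}\label{lem:cost}
For every test function $h$,
\[
\sum_u\left\|\int h\,(g_u\wedge g_{u^-})(F)\,\dbar\phi_u\,d\area\right\|_1\le C\|h\|_F ,
\]
where $u$ runs over the marked vertices other than the roots.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cauchy}(1),
\[
Y_u:=\int(\phi_u\circ\zeta)\,N\,dx=2i\int H\,\dbar\phi_u\,d\area .
\]
These matrices are symmetric. If $u$ is not a leaf, then $Y_u$ is the sum of the matrices at its children.

For a vertex $v$, let $\Pi_{v,jk}$ be the orthogonal projection of $\mathcal P_6$ onto $(q^{\A_v}_{jk})^2\mathcal P_2$. Multiplication by $(q^{\A_v}_{jk})^2$ is bounded below on $\mathcal P_2$, uniformly in $\A_v\in Z\times Z$, by compactness. So every unit vector $p$ in the range of $\Pi_{v,jk}$ satisfies $|p(w)|\le CQ_{\A_v}(w)$ on $Z$. Since $Hp=h\,p(F)\,\mon(F)$, it follows that
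\begin{equation}\label{eq:ann}
\|Y_v\Pi_{v,jk}\|_1\le C\E_v .
\end{equation}

Let $u$ be marked, with reference vertex $v$, and let $\Psi$ be an entry of $g_u\wedge g_{u^-}$. Every monomial of degree at most $3$ is a product $pp'$ of monomials in $\mathcal P_2$. For $q=q_{jk}^{\A_v}$,
\[
2i\int h\,(q^4pp')(F)\,\dbar\phi_u\,d\area=(q^2p)^T\,Y_u\,(q^2p').
\]
Lemma \ref{lem:interp} therefore gives
\begin{equation}\label{eq:one}
\left|\int h\,\Psi(F)\,\dbar\phi_u\,d\area\right|\le C\E_u+C\sum_{j,k}\|\Pi_{v,jk}^TY_u\Pi_{v,jk}\|_1 .
\end{equation}

Let $\mathcal M$ be either the set of major vertices or the set of marked vertices. Let $v\in\mathcal M$ be a vertex that is not a leaf. Follow each branch down from $v$ until it first reaches another vertex of $\mathcal M$ or a leaf, and let $\mathcal S(v)$ be the set of vertices so reached. Then $Y_v=\sum_{u\in\mathcal S(v)}Y_u$. By Lemma \ref{lem:matrix}(3) and \eqref{eq:ann},
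\[
\sum_{u\in\mathcal S(v)}\|\Pi_{v,jk}^TY_u\Pi_{v,jk}\|_1\le\sum_{u\in\mathcal S(v)}\|Y_u\|_1-\|Y_v\|_1+C\E_v .
\]
Now sum over all such $v$. The differences telescope to at most
\[
\sum_{u\text{ a leaf}}\|Y_u\|_1\le\int\|N\|_1\,dx .
\]
By \eqref{eq:N} and \eqref{eq:sumE}, the whole sum is at most $C\|h\|_F$.

A major vertex with reference vertex $v$ belongs to $\mathcal S(v)$ for the first choice of $\mathcal M$. A minor one belongs to $\mathcal S(v)$ for the second choice. So summing \eqref{eq:one} over $u$, and using \eqref{eq:sumE} again, proves the lemma.
\end{proof}

\section{\textbf{Proofs of Main Theorem (1), (2) and (3)}}

\begin{proof}[Proof of Main Theorem (1)]
Suppose first that $F$ is regular, and use the notation of Section 5. Let $g_\infty=g_\A$ for $\A=(F_+(\infty),F_-(\infty))$, and put $g_{v^-}=g_\infty$ when $v$ is a root. Define
\[
\psi_v=\phi_v-\sum_{u:\,u^-=v}\phi_u,\qquad\psi_\infty=1-\sum_{v\text{ a root}}\phi_v .
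\]
These functions are nonnegative and Lipschitz, and their sum is $1$. On $\Omega$, put
\[
G^0=\psi_\infty\,g_\infty(F)+\sum_v\psi_v\,g_v(F).
\]
Then
\begin{equation}\label{eq:G0}
F\cdot G^0=1,\qquad|G^0|\le C,\qquad|[G^0]|\le C|[F]| .
\end{equation}
By the choice of $R$, we have $\psi_\infty\,\dbar(g_\infty\circ F)=0$. Summation by parts along the tree gives
\[
\dbar G^0=\sum_{v\text{ marked}}\dbar\phi_v\,(g_v-g_{v^-})(F)+\sum_v\psi_v\,\dbar(g_v\circ F)\quad\text{in }\Omega .
\]
Define the antisymmetric matrix function
\[
\omega=\sum_{v\text{ marked}}\dbar\phi_v\,(g_v\wedge g_{v^-})(F)+\sum_v\psi_v\,\dbar(g_v\circ F)\wedge g_v(F).
\]
Since $F\cdot g_v(F)=1$ and $F\cdot\dbar(g_v\circ F)=0$, we have $\omega F=\dbar G^0$.

We claim that $\omega$ is bounded with compact support, and that
\begin{equation}\label{eq:claim}
\left\|\int h\,\omega\,d\area\right\|_1\le C\|h\|_F\qquad\text{for every test function }h .
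\end{equation}

Consider the second sum in $\omega$. By Lemma \ref{lem:blocks}(1), $\dbar(g_v\circ F)$ vanishes wherever $F\in B(\A_v,\eta)$. By \eqref{eq:leaf}, the leaves contribute nothing. For any other vertex, $|y|\ge\ell_v/2$ on the support of $\psi_v$, so $|F'|\le C/\ell_v$ there. Also $Q_{\A_v}\ge\eta^4$ off $B(\A_v,\eta)$. Hence
\[
|\psi_v\,\dbar(g_v\circ F)|\le C\,\frac{\theta_v}{\ell_v}\,Q_{\A_v}(F)\quad\text{on }\Delta_{I_v}.
\]
Thus $\omega$ is bounded, and by \eqref{eq:sumE} the second sum contributes at most $C\|h\|_F$ to \eqref{eq:claim}.

In the first sum, the vertices other than the roots are covered by Lemma \ref{lem:cost}. By Lemma \ref{lem:cauchy}(3), each of the three roots contributes at most
\[
\frac CR\int_{\Delta_{I_v}}|h|\,d\area\le C\int|[h]|\,dx\le C\|h\|_F .
\]
This proves \eqref{eq:claim}.

Apply Lemma \ref{lem:dual} to the entries of $\omega$ above the diagonal. We obtain a bounded antisymmetric matrix function $b$ with $\dbar b=\omega$ in $\Omega$, whose entries have boundary values bounded by $C$ and jumps bounded by $C|[F]|$. Put
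\[
G=G^0-bF .
\]
Then $G$ is bounded and $\dbar G=0$ in $\Omega$, so $G\in H^\infty(\Omega)^n$. Antisymmetry gives $F\cdot bF=0$, so $F\cdot G=1$. From \eqref{eq:G0} and the identity $[bF]=[b]F_++b_-[F]$, we get $|G_\pm|\le C$ and $|[G]|\le C|[F]|$. By Lemma \ref{lem:cauchy}(2), $|G|\le C$ on $\Omega$.

Now let $F$ be arbitrary. Let $\Phi_\pm$ be conformal maps of the unit disk onto $\Omega_\pm$. For $0<r<1$, define $F^r$ by $F^r(\Phi_\pm(\lambda))=F(\Phi_\pm(r\lambda))$. By Carath\'eodory's theorem, $F^r$ is regular, and it takes values in $Z$. As $r\to1$, we have $F^r\to F$ on $\Omega$. By Lindel\"of's theorem, $F^r_\pm(x)\to F_\pm(x)$ whenever the limit $F_\pm(x)$ exists, hence almost everywhere.

Let $G^r$ be the solution just constructed for $F^r$. Along some sequence $r\to1$, the functions $G^r$ converge locally uniformly on $\Omega$ to a function $G$ with $F\cdot G=1$ and $|G|\le C$. By Lemma \ref{lem:cauchy}(1), $[G^r]\to[G]$ weak-star in $L^\infty(\R)$. So, for every bounded measurable set $B\subset\R$,
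\[
\int_B|[G]|\,dx\le\liminf\int_B|[G^r]|\,dx\le C\int_B|[F]|\,dx .
\]
Hence $|[G]|\le C|[F]|$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Main Theorem (2) and (3)]
After multiplying the data by a constant, we may assume that $\delta\le|F|\le1$ for some $\delta>0$. Let $G$ be given by (1). If $[F]=0$ almost everywhere on $\zeta^{-1}(E)$, then the same is true of $[G]$. This proves (2).

For (3), restrict $F$ to $\Omega$ and apply (2) with $E=\Gamma\setminus K$. By Lemma \ref{lem:cauchy}(1), $\dbar G=0$ in $\C\setminus K$ in the sense of distributions. By Weyl's lemma, $G$ extends analytically to $\C\setminus K$. The relations $F\cdot G=1$ and $|G|\le C$ extend by continuity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
Let $U=\C_\infty\setminus K$. We may assume that $H^\infty(U)$ contains nonconstant functions. We use Gamelin's localization theorem \cite{G}. It implies that whether the fiber of the maximal ideal space of $H^\infty(U)$ over a point $\lambda\in\partial U$ lies in the closure of $U$ depends only on the part of $U$ in an arbitrarily small neighborhood of $\lambda$.

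Choose a closed disk $B$ centered at $\lambda$ such that $K\cap B$ lies on a rotated graph $\Gamma$ of slope less than one. Let $K_1$ be the union of $K\cap B$ and a closed arc of $\Gamma$ disjoint from $B$. The open set $U_1=\C_\infty\setminus K_1$ agrees with $U$ near $\lambda$. By Main Theorem (3), it is dense in the maximal ideal space of $H^\infty(U_1)$. So the fiber over $\lambda$ for $H^\infty(U)$ lies in the closure of $U$. As $\lambda$ is arbitrary, $U$ is dense.

Finally, an embedded $C^1$ curve is locally contained in a rotated graph of arbitrarily small slope.
\end{proof}

\end{document}
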